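\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newenvironment{pf}{\noindent{\it Proof.} }{\hfill$\blacksquare$\medskip}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}

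\title{Ideal growth in dimension three and\\ two-generator metabelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number $a_n(R)$ of ideals of colength $n$ in a three-dimensional regular local ring $R$ with finite residue field $\F_q$. We prove that $\log_q a_n(R)\sim(3n/4)^{4/3}$. This holds for every $q$, in equal and in mixed characteristic, and uniformly in $R$.

As an application, we show that the number of ideals of index at most $X$ in $\Z[x,y]$ and the number of two-generator metabelian groups of order at most $X$ both have binary logarithm asymptotic to $(\frac34\log_2X)^{4/3}$. The proof combines a count of pairs of nested ideals with an inequality for modules of finite length on a surface germ.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the number of ideals of finite index in commutative rings of Krull dimension three. For regular rings of smaller dimension there are exact formulas. In dimension one they are the Euler factors of the Dedekind zeta function. In dimension two, Lustig \cite{Lu} showed that the ideals of a regular local ring with residue field $\F_q$, counted by colength, have the generating series $\prod_{i\ge1}(1-q^{i-1}t^i)^{-1}$.

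Higher dimensions were studied by Segal \cite{Se} in connection with the normal subgroup growth of metabelian groups; see also \cite[Chapter 9]{LS}. From dimension three on, the number of ideals of index at most $X$ is no longer polynomial in $X$. Segal placed it between two functions of the form $X^{c(\log X)^\alpha}$ with $0<\alpha<1$. More recently Barnea and Schlage-Puchta \cite{BS2} estimated the number of ideals in power series rings over $\F_p$. The usual lower bounds in this subject count the subspaces of a single layer, and the usual upper bounds count chains; the gap between these methods is discussed in \cite[\S4]{BS1}. As far as we know, the logarithm of the number of ideals has not been determined asymptotically for any ring of dimension three. We determine it for the regular ones.

\subsection{Local rings}

Let $(R,\m)$ be a regular local ring of dimension three with finite residue field $\F_q$, for instance $\F_q[[x,y,z]]$ or $\Z_p[[x,y]]$. Denote by $a_n(R)$ the number of ideals of colength $n$, that is, of index $q^n$.

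\begin{thm}\label{thm:main}
As $n\to\infty$,
\[
\log_q a_n(R)=(1+o(1))\Big(\frac{3n}4\Big)^{4/3},
\]
uniformly in $R$ and $q$.
\end{thm}

Theorem \ref{thm:main} is proved in \S\ref{sec:local}. The lower bound is a variant of Iarrobino's construction \cite{Ia} of ideals between $\m^{k+1}$ and $\m^k$. The new part is the upper bound.

\begin{rmk}
a) The exponent $4/3$ is familiar from the Hilbert scheme of $n$ points on a smooth threefold. Its dimension has order $n^{4/3}$ by \cite{Ia,BI}, and Ramkumar and Sammartano \cite{RS} bounded it by $3.64\,n^{4/3}$ for large $n$. For comparison, $(3/4)^{4/3}\approx0.681$.

b) A bound on the dimension does not control the number of points over a fixed field such as $\F_2$, since the number and the degrees of the components also contribute. Nor does it apply to $\Z_p[[x,y]]$. Our argument counts ideals directly.
\end{rmk}

\subsection{Finitely generated rings and metabelian groups}

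The uniformity in Theorem \ref{thm:main} gives a global statement.

\begin{cor}\label{cor:rings}
Let $\Lambda\neq0$ be a finitely generated regular ring all of whose maximal ideals have height three. Let $q_0$ be the least size of a residue field of $\Lambda$, and let $s(X)$ be the number of ideals of index at most $X$. Then
\[
\log_{q_0}s(X)\sim\Big(\tfrac34\log_{q_0}X\Big)^{4/3}.
\]
In particular this holds for $\Z[x,y]$ with $q_0=2$.
\end{cor}

The derived subgroup of the free metabelian group of rank two is isomorphic to $\Z[x^{\pm1},y^{\pm1}]$. This leads to the following enumeration.

\begin{cor}\label{cor:groups}
The number of isomorphism classes of metabelian groups generated by two elements is
\begin{enumerate}
\item $p^{(1+o(1))(3n/4)^{4/3}}$ for groups of order $p^n$, with $p$ prime and $n\to\infty$;
\item $2^{(1+o(1))(\frac34\log_2X)^{4/3}}$ for groups of order at most $X$, with $X\to\infty$.
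\end{enumerate}
The same formulas count the normal subgroups of index $p^n$, respectively at most $X$, in the free metabelian group of rank two.
\end{cor}

\subsection{Three kinds of ideals}

The derivative of $(3n/4)^{4/3}$ is $\beta=(3n/4)^{1/3}$. We want to recover most ideals $N$ from a larger ideal, at a cost of about $q^\beta$ choices per unit of colength.

The natural larger ideal is $N:z$ for a general $z\in\m$. Let $J$ be the image of $N$ in $R/zR$, and let $Q=(N:z)/N$ have length $h$. The cost of this step is essentially the size of $\Hom(J,Q)$. We bound the length of that module by about $\beta h$, provided that certain \emph{defects} $\tau_P$ of $Q$, attached to infinitely near points $P$, are small.

If a defect is large, we show that one of two things happens. Either $R/N$ has many submodules supported on a curve, and one of them can be removed at the required cost; we call such ideals \emph{removable}. Or $N$ sits asymmetrically in the correspondence that adds a small module to $R/N$ and then removes one; we call such ideals \emph{special}, and a double count shows that they are rare. For modules of length one these are the Hecke correspondences of \cite{Na}. On surfaces, Ellingsrud and Lehn \cite{EL} bounded dimensions by comparing the fibres of their two projections.

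\subsection*{Contents of the paper}

In \S\ref{sec:surface} we attach multiplicities and defects to a module of finite length on a surface germ. In \S\ref{sec:curves} we relate the defects to a pairing defined by two curves. In \S\ref{sec:corr} we count special and removable ideals, and in \S\ref{sec:plane} we count the remaining ones. The theorem and its corollaries are deduced in \S\ref{sec:proofs}. In \S\ref{sec:higher} we comment on higher dimensions. Appendix \ref{app} contains a descent lemma, needed because general planes and curves are not defined over $\F_q$.

\section{Multiplicities of modules on a surface germ}\label{sec:surface}

\subsection{Conventions}\label{sec:conv}

We write $\ell(M)$ for the length of a module, $\mu(M)$ for its minimal number of generators, $M^\vee$ for its Matlis dual, and $M[x]$ for the kernel of $x$ on $M$. The lengths of $\Hom$ and $\Ext^i$ are denoted by $\hom$ and $\ext^i$. For $Q$ of finite length we have $\ell(Q[x])=\ell(Q/xQ)$ and $\hom(M,Q)=\ell(M\otimes Q^\vee)$.

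In this section $(S,\n)$ is a complete regular local ring of dimension two with algebraically closed residue field. The modules $G,Q,F$ have finite length, and $J$ is an ideal of finite colength. We use three standard facts.

\begin{enumerate}
\item[(F1)] A one-dimensional Cohen--Macaulay module is the cokernel of an injective square matrix. If $O$ is the normalization of a branch, then $\Ext^1(O,S)\cong O$. Hence $\Ext^1(O,Q)\cong Q\otimes O$ functorially in $Q$, and $\hom(O,Q)=\ell(Q\otimes O)$.
\item[(F2)] Let $\Gamma$ be one-dimensional and Cohen--Macaulay, and let $\phi$ be an $r\times r$ matrix whose determinant is injective on $\Gamma$. Then $\phi$ is injective on $\Gamma^r$, and its cokernel has length $\ell(\Gamma/(\det\phi)\Gamma)$. This number depends only on $\det\phi$ and the cycle of $\Gamma$ \cite[\S A.2]{Fu}.
\item[(F3)] We have $\hom(J,F)-\ell(F)=\ext^1(J,F)=\hom(F,S/J)$. The first equality comes from the Hilbert--Burch resolution of $J$. The second is the duality between $\Ext^2(S/J,F)$ and $\Hom(F,S/J)$.
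\end{enumerate}

Let $P_0$ be the closed point of $\Spec S$. For a point $P$ equal or infinitely near to $P_0$, let $(S_P,\n_P)$ be its complete local ring and $D_P$ the exceptional curve of its blow-up. We write $P'\to P$ if $P'$ is a closed point of $D_P$, and $P'\ge P$ if $P'$ is equal or infinitely near to $P$. A \emph{cluster} is a finite set of points that contains the predecessors of its members.

\subsection{The point basis of a module}

Put $G_{P_0}=G$. For $P'\to P$, let $G_{P'}$ be the largest submodule of finite length in $G_P\otimes_{S_P}S_{P'}$. Let $\sigma_P=\sigma_P(G)$ be the length of the pullback of $G_P$ at the generic point of $D_P$. Then $\sigma_P\ge\mu(G_P)$.

\begin{lmm}\label{lem:noether}
Let $P'\to P$, and let $e\in S_{P'}$ be an equation of $D_P$. Let $\Gamma$ be a one-dimensional Cohen--Macaulay $S_{P'}$-module on which $e$ is injective. Then
\[
\ell(G_P\otimes_{S_P}\Gamma)=\sigma_P\,\ell(\Gamma/e\Gamma)+\ell(G_{P'}\otimes_{S_{P'}}\Gamma).
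\]
\end{lmm}

\begin{pf}
The module $M=(G_P\otimes S_{P'})/G_{P'}$ is the cokernel of a square matrix whose determinant is $e^{\sigma_P}$ times a unit. By (F2), $\Tor_1(M,\Gamma)=0$ and $\ell(M\otimes\Gamma)=\sigma_P\ell(\Gamma/e\Gamma)$.
\end{pf}

We call $u\in\n_P\setminus\n_P^2$ \emph{general for $G$} if the strict transform of $\{u=0\}$ meets $D_P$ at a point $P'$ with $G_{P'}=0$. This excludes finitely many tangent directions. For such $u$, Lemma \ref{lem:noether} gives $\ell(G_P/uG_P)=\sigma_P$.

Given a regular system of parameters $u,w$ of $S_P$, both general for $G$, we define the \emph{defect}
\[
\tau_P=2\sigma_P-\ell(G_P/uwG_P)\ge0.
\]
We also put $\ell_P=\ell(G_P)$, and $s_{P'}=\ell(G_{P'}/eG_{P'})$ for $P'\to P$ and $e$ as above.

\begin{lmm}\label{lem:blowup}
With sums taken over $P'\to P$, we have
\begin{align}
\sum\ell_{P'}&\le\ell_P-\sigma_P,\label{eq:a}\\
\sum s_{P'}&\le\sigma_P,\label{eq:b}\\
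\sum(\ell_{P'}-s_{P'})&\le\ell_P-2\sigma_P+\tau_P.\label{eq:c}
\end{align}
\end{lmm}

\begin{pf}
Let $Y$ be the blow-up of $\Spec S_P$, let $D=D_P$, and let $\cG$ be the pullback of $G_P$. A minimal presentation gives $0\to\cM\to\cO_Y^r\to\cG\to0$, where $\cM\subset\n_P\cO_Y^r$ is globally generated. We have $H^1(\cO_Y)=0$, and $H^2$ vanishes on $Y$, so $H^1(\cM)=0$. Thus $H=H^0(\cG)$ is a quotient of $G_P$.

The largest zero-dimensional subsheaf $\cG^\circ\subset\cG$ has module of sections $Z=\bigoplus G_{P'}\subset H$. We claim that $Z\subset uH$.

Since $\cG/\n_P\cG=\cO_D^r$, we have $\cG^\circ\subset\n_P\cG$. The element $u$ generates $\n_P\cO_Y$ at all points of $D$ but one, and that point is not in the support of $\cG^\circ$. Hence $\cG^\circ\subset u\cG$, and it suffices to prove $H^1(\cG[u])=0$. The subsheaf of $\cG[u]$ killed by $\n_P$ has finite colength. It is isomorphic to
\[
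\Tor_1^{\cO_Y}(\cG,\cO_D)\otimes\cO_Y(D)=\cM|_D\otimes\cO_D(-1).
\]
This is a quotient of a sum of copies of $\cO_{\mathbf P^1}(-1)$, so its $H^1$ vanishes. The claim follows.

On each $G_{P'}$ the element $w$ acts as $e$ times a unit. The three inequalities now read
\[
\ell(Z)\le\ell(uG_P),\qquad \ell(Z[w])\le\ell(H/wH)\le\sigma_P,\qquad \ell(wZ)\le\ell(uwG_P).
\]
\end{pf}

By \eqref{eq:a} and induction on the length, almost all $G_P$ vanish and
\begin{equation}\label{eq:sum}
\sum_P\sigma_P(G)\le\ell(G).
\end{equation}
Let $\gamma$ be a branch through $P$, with normalization $O$ and multiplicities $m_{P'}(\gamma)$. Iterating Lemma \ref{lem:noether} gives Noether's formula
\begin{equation}\label{eq:noether}
\ell(G_P\otimes O)=\sum_{P'\ge P}m_{P'}(\gamma)\,\sigma_{P'}.
\end{equation}
In particular $\sigma_{P'}\le s_{P'}\le\sigma_P$ for $P'\to P$.

For $G=S/J$, the module $G_P$ is the quotient of $S_P$ by the weak transform of $J$. So $(\sigma_P)$ is the classical point basis of $J$. The Hoskin--Deligne formula \cite[\S14.5]{HS} says that $\sum\sigma_P(\sigma_P+1)/2$ is the colength of the integral closure of $J$. Therefore
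\begin{equation}\label{eq:HD}
\sum_P\sigma_P(S/J)^2\le2\,\ell(S/J).
\end{equation}

\subsection{Homomorphisms from an ideal}

\begin{lmm}\label{lem:rankone}
Let $\Gamma$ be a torsion-free module of rank one on a branch with normalization $O$. Then $\ell(G\otimes\Gamma)\le\ell(G\otimes O)$.
\end{lmm}

\begin{pf}
In a presentation matrix of $G$ with $r$ generators, choose an $r\times r$ submatrix $\phi$ whose determinant has the least valuation in $O$. This valuation is $\ell(G\otimes O)$. The module $G\otimes\Gamma$ is a quotient of $\Gamma^r/\phi\Gamma^r$, and (F2) applies.
\end{pf}

\begin{prp}\label{prp:hom}
We have $\hom(J,Q)\le\ell(Q)+\big(2\ell(S/J)\sum_P\sigma_P(Q^\vee)^2\big)^{1/2}$.
\end{prp}

\begin{pf}
Put $G=Q^\vee$. The points with $\sigma_P(G)>0$ form a cluster. Since the residue field is infinite, there is a nonzero $g\in J$ with the same order as $J$ along $D_P$ for all $P$ in this cluster. At these points the curve $\{g=0\}$ has multiplicities $\sigma_P(S/J)$.

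The module $J/gS$ is filtered by torsion-free modules of rank one on the branches of $g$, counted with repetitions. By Lemma \ref{lem:rankone} and \eqref{eq:noether},
\[
\ell(J\otimes G)\le\ell(G)+\sum_P\sigma_P(S/J)\,\sigma_P(G).
\]
Now apply the Cauchy--Schwarz inequality and \eqref{eq:HD}.
\end{pf}

\subsection{A numerical lemma}

By \eqref{eq:sum} we have $\sum\sigma_P^2\le\ell(G)^2$. When the defects are small this improves by a factor of four. We state the argument for abstract numbers, because it is used twice.

Let $\ell_P,\sigma_P\ge0$ be almost all zero. For a smooth germ $u$ through $P$, let $s_P(u)$ be the sum of the $\sigma_{P'}$ over the points $P'\ge P$ lying on $u$. For $P'\to P$ put $s_{P'}=s_{P'}(D_P)$.

\begin{lmm}\label{lem:num}
Let $\cK$ be a cluster, and let $\eta\ge\sigma_P$ for all $P\notin\cK$. Suppose that \eqref{eq:b} and \eqref{eq:c} hold for $P\in\cK$, with some $\tau_P\ge0$. Suppose also that
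\begin{equation}\label{eq:d}
s_P(u)+s_P(w)\le\ell_P+\sigma_P
\end{equation}
for all $P$ and all transversal smooth germs $u,w$ through $P$. Then
\[
\sum_{P\in\cK}\sigma_P^2\le\frac14\Big(\ell_{P_0}+\sum_{P\in\cK}(\tau_P+2\eta)\Big)^2.
\]
\end{lmm}

\begin{pf}
Let $L_P=\ell_P+\sum(\tau_{P'}+2\eta)$, the sum being over $P'\in\cK$ with $P'\ge P$. For $P\in\cK$, inequality \eqref{eq:c} becomes
\begin{equation}\label{eq:L}
\sum_{P'\to P}(L_{P'}-s_{P'})\le L_P-2\sigma_P-2\eta.
\end{equation}
Every term on the left is nonnegative by \eqref{eq:d}.

We first show by descending induction that $s_P(u)+s_P(w)\le L_P$ for $P\in\cK$ and transversal $u,w$. The strict transform $u'$ of $u$ meets $D_P$ transversally at a point $P'$. We have $s_{P'}(u')\le L_{P'}-s_{P'}+\eta$, by induction if $P'\in\cK$ and by \eqref{eq:d} otherwise. The same holds for $w$ at a different point of $D_P$. Since $s_P(u)=\sigma_P+s_{P'}(u')$, the assertion follows from \eqref{eq:L}.

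So for $P'\in\cK$ with $P'\to P$ we have $\sigma_{P'}\le s_{P'}\le L_{P'}-\sigma_{P'}$. Together with \eqref{eq:b} this gives
\[
\sigma_{P'}(L_{P'}-\sigma_{P'})\le s_{P'}(L_{P'}-s_{P'})\le\sigma_P(L_{P'}-s_{P'}).
\]
A second descending induction, again using \eqref{eq:L}, shows that for $P\in\cK$
\[
\sum_{P'\in\cK,\ P'\ge P}\sigma_{P'}^2\le\sigma_P^2+\sigma_P(L_P-2\sigma_P)=\sigma_P(L_P-\sigma_P).
\]
For $P=P_0$ the right side is at most $L_{P_0}^2/4$.
\end{pf}

The lemma applies to every module $G$. Indeed $s_P(u)=\ell(G_P/uG_P)$ by \eqref{eq:noether}, and \eqref{eq:d} holds because $\ell(uG_P)+\ell(wG_P)\ge\ell_P-\mu(G_P)$.

\section{Test curves}\label{sec:curves}

In this section the residue field of $S$ may also be finite. The numbers $\sigma_P$ and $\tau_P$ are then computed over the completed maximal unramified extension. This base change preserves all the lengths that occur.

\subsection{First estimates}\label{sec:first}

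Let $P=P_r\to\dots\to P_0$ be points rational over the residue field. We call $r$ the \emph{level} of $P$. Let $u,w$ be a regular system of parameters of $S_P$, both transversal to the exceptional curves through $P$. Put
\[
O=S_P/uS_P,\qquad O'=S_P/wS_P,\qquad \Gamma=S_P/uwS_P.
\]
The \emph{test curves} $O$ and $O'$ are normalizations of branches of $\Spec S$. Let $t$ and $t'$ be their uniformizers. Multiplication by $u$ gives an exact sequence
\begin{equation}\label{eq:Gamma}
0\to O'\to\Gamma\to O\to0.
\end{equation}

The two branches have the same multiplicities $m_0,\dots,m_r$ at $P_0,\dots,P_r$, and $m_r=1$. For $i<r$, the proximity equality says that $m_i$ is the sum of the $m_j$ over those $P_j$, $i<j\le r$, that lie on the strict transform of $D_{P_i}$. Hence
\begin{equation}\label{eq:prox}
m_i\le m_{i+1}+\dots+m_r\quad(i<r),\qquad d:=m_0+\dots+m_r\le2^r.
\end{equation}

\begin{lmm}\label{lem:v}
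Suppose that $u$ is general for $S/J$, and put $v=\ell(O/JO)$.
\begin{enumerate}
\item We have $v\le(d+1)\sqrt{\ell(S/J)/2}$.
\item For every $S$-module quotient $F$ of $O$ of finite length,
\[
\hom(J,F)\le\ell(F)+v,\qquad \ext^1(J,F)\le v,\qquad \hom(Q,F)\le\hom(O,Q).
\]
\end{enumerate}
\end{lmm}

\begin{pf}
(1) Apply Lemma \ref{lem:num} to $\cK=\{P_0,\dots,P_r\}$, with $\sigma_{P_i}=m_i$ and $\ell_{P_i}=1+m_i+\dots+m_r$. All other numbers, including $\eta$ and the $\tau_P$, are zero. The proximity equality says $s_{P_{i+1}}=m_i$, which gives \eqref{eq:b} and \eqref{eq:c}. Inequality \eqref{eq:d} holds because two transversal germs through $P_i$ cannot both pass through $P_{i+1}$. Thus $\sum m_i^2\le(d+1)^2/4$. By \eqref{eq:noether}, $v=\sum m_i\sigma_{P_i}(S/J)$. The Cauchy--Schwarz inequality and \eqref{eq:HD} finish the proof.

(2) The first two bounds follow from (F3), since $\hom(F,S/J)\le\hom(O,S/J)=v$. For the third, write $F=O/W$. Then $F^\vee\cong\Ext^2(F,S)$ is a quotient of $\Ext^1(W,S)$, which is torsion-free of rank one on the branch. By Lemma \ref{lem:rankone} and (F1), $\ell(Q\otimes F^\vee)\le\ell(Q\otimes O)=\hom(O,Q)$.
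\end{pf}

The number $d+1$ is the log discrepancy of $D_P$. So part (1) is the two-dimensional case of the inequality between colength and log canonical threshold in \cite{dFEM}. The proof above does not depend on the characteristic.

\subsection{The defect and the rank of a pairing}

Put $E=O/t^dO$ and $E'=O'/t'^dO'$.

\begin{lmm}\label{lem:E}
\begin{enumerate}
\item Every $S$-linear map $\psi:E'^{\,s}\to E^s$ sends $t'^{d-1}E'^{\,s}$ into $t^{d-1}E^s$. If this restriction is surjective, then so is $\psi$.
\item The projection $O'\to O'/t'^{d-1}O'$ extends to an $S$-linear map on $\Gamma$.
\end{enumerate}
\end{lmm}

\begin{pf}
For $i<r$ choose parameters $x_i,y_i$ of $S_{P_i}$ such that $y_i$ generates $\n_{P_i}S_{P_{i+1}}$. Then $y_i$ has valuation $m_i$ in $O$ and in $O'$. The ring $S_{P_{i+1}}$ is a completion of $S_{P_i}[x_i/y_i]$.

(1) Let $E_i=y_0\cdots y_{i-1}E^s$, and define $E'_i$ in the same way. Then $E_r=t^{d-1}E^s$. The map $\psi$ restricts to $S_{P_i}$-linear maps $\psi_i:E_i'\to E_i$. Indeed, if $\psi_i$ is $S_{P_i}$-linear, then it sends $y_iE'_i$ into $y_iE_i$ and commutes there with $x_i/y_i$.

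By \eqref{eq:prox} we have $E_i[y_i]\subset y_iE_i$. Suppose that $\psi_{i+1}$ is surjective and let $e\in E_i$. Then $y_ie=y_i\psi_i(e')$ for some $e'$, so $e-\psi_i(e')\in y_iE_i$. Thus $\psi_i$ is surjective by Nakayama's lemma.

(2) By descending induction we construct $S_{P_i}$-linear maps $\chi_i:\Gamma\to O'/y_i\cdots y_{r-1}O'$ extending the projection. We start with $\chi_r=0$, and $\chi_0$ is the required map.

Let $K=\ker\chi_{i+1}$ and $K_0=K\cap O'=y_{i+1}\cdots y_{r-1}O'$. Then $K+O'=\Gamma$ and $K/K_0\cong O$. Since $y_i$ is injective on $O$, the map $K_0/y_iK_0\to K/y_iK$ is injective. Both sides are killed by $\n_{P_i}$, so this map has an $S_{P_i}$-linear retraction. We obtain a map $K\to K_0/y_iK_0\subset O'/y_iK_0$. It agrees on $K_0$ with the projection of $O'$, and the two maps glue to $\chi_i$.
\end{pf}

For $\varphi:E'\to Q$ and $\alpha:Q\to E$, define an element $\langle\varphi,\alpha\rangle$ of the residue field by
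\[
\alpha\varphi(t'^{d-1})=\langle\varphi,\alpha\rangle\,t^{d-1}.
\]
This pairing is $S$-bilinear. We regard $H'=\Hom_S(O',Q)$ as an $O'$-module and $C=Q\otimes_SO$ as an $O$-module.

\begin{prp}\label{prp:pairing}
Suppose that $u$ and $w$ are general for $Q^\vee$. Then the pairing has rank at least
\[
\tau_P(Q^\vee)-\ell(t'^dH')-\ell(t^dC).
\]
\end{prp}

\begin{pf}
Apply Lemma \ref{lem:noether} at $P_0,\dots,P_{r-1}$ to $O$, $O'$ and $\Gamma$. The terms contributed by these points are additive in \eqref{eq:Gamma}. Therefore
\[
\tau_P(Q^\vee)=\hom(O,Q)+\hom(O',Q)-\hom(\Gamma,Q).
\]
This is the length of the image of the connecting map $\partial:H'\to\Ext^1(O,Q)\cong C$.

The submodule $\Hom(E',Q)=H'[t'^d]$ has colength $\ell(t'^dH')$ in $H'$. So the image of the induced map $\bar\partial:\Hom(E',Q)\to C/t^dC=Q\otimes E$ has at least the stated length. It remains to show that $\bar\partial$ kills the left kernel of the pairing.

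By Lemma \ref{lem:E}(2), the image of the class of \eqref{eq:Gamma} in $\Ext^1(O,E')\cong E'\otimes O$ has the form $t'^{d-1}\otimes c$. Hence $\partial\varphi=\varphi(t'^{d-1})\otimes c$. If $\varphi$ is in the left kernel, then every map $Q\to E$ kills $\varphi(t'^{d-1})$. Since $E^\vee\cong E$, the dual of $Q\otimes E$ is $\Hom(Q,E)$. It follows that $\bar\partial\varphi=0$.
\end{pf}

\section{Adding and removing submodules}\label{sec:corr}

From now on $R$ is as in Theorem \ref{thm:main}, and we may assume that it is complete. We write $a_n=a_n(R)$. For an ideal $N$ of colength $n\ge1$ we put $A=R/N$.

By d\'evissage, $\ext^1(E,F)\le3\ell(E)\ell(F)$ for modules of finite length. Hence $\mu(N)\le3n$ and $a_n\le q^{3n^2}$. For the same reason there are at most $q^{2\lambda^2}$ modules of length $\lambda$ up to isomorphism.

\subsection{Special ideals}

\begin{defn}\label{def:special}
The ideal $N$ is \emph{special} if there are a module $E$ with $0<\ell(E)\le n^{1/20}$ and an integer $j\ge0$ such that
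\begin{enumerate}
\item[(i)] some homomorphism $\alpha:N\to E$ maps $N\cap\m^j$ onto $E$;
\item[(ii)] $\hom(E,A)-\hom(E,\m^jA)\ge n^{1/8}$.
\end{enumerate}
\end{defn}

\begin{prp}\label{prp:special}
If $n$ exceeds an absolute constant, then at most $a_n/2$ ideals of colength $n$ are special.
\end{prp}

\begin{pf}
Fix $E$ of length $\lambda$, the integer $j$, and the value $c=\hom(N,E)$. Let $\mathcal A$ be the set of special ideals with these data. Let $\mathcal B$ be the set of kernels $N^-$ of the maps $\alpha$ in (i), for $N\in\mathcal A$, and write $A^-=R/N^-$.

A map that agrees with a given $\alpha$ on $\lambda$ suitable elements of $N\cap\m^j$ again satisfies (i). So each $N\in\mathcal A$ has at least $q^{c-\lambda^2}$ such maps. The pair $(N,\alpha)$ is determined by $N^-$ and the embedding $\iota:E\cong N/N^-\subset A^-$, whose image lies in $\m^jA^-$.

The cokernel of $\Hom(E,A^-)\to\Hom(E,A)$ has length at most $3\lambda^2$. By (ii), the submodule $\Hom(E,\m^jA^-)$ therefore has colength at least $n^{1/8}-3\lambda^2$ in $\Hom(E,A^-)$. Thus
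\[
|\mathcal A|\,q^{c-\lambda^2}\le q^{3\lambda^2-n^{1/8}}\sum_{N^-\in\mathcal B}q^{\hom(E,A^-)}.
\]

Choose a linear retraction $\pi:\soc A^-\to\iota(\soc E)$. Every $\iota':E\to A^-$ with $\pi\iota'=\pi\iota$ on $\soc E$ is injective. So there are at least $q^{\hom(E,A^-)-\lambda^2}$ embeddings $\iota'$. Each of them gives an ideal $N'$ of colength $n$ and a surjection $N'\to E$, and these determine $(N^-,\iota')$. Moreover
\[
\hom(N',E)\le\hom(N^-,E)+\lambda^2\le c+4\lambda^2.
\]
Hence $\sum_{\mathcal B}q^{\hom(E,A^-)-\lambda^2}\le a_nq^{c+4\lambda^2}$. Combining the two estimates gives $|\mathcal A|\le a_nq^{9\lambda^2-n^{1/8}}$.

Finally, $j\le n$ because $\m^{n+1}\subset\m N$, and $c\le3n^2$. Since $\lambda^2\le n^{1/10}$, the sum over all $(E,j,c)$ is at most $a_n/2$ for large $n$.
\end{pf}

\subsection{Removable ideals}

Let $\cT$ be a finite family of discrete valuation rings $O$, each finite over $R$ and with $\ell_R(O/\m O)\le\nu$. Let $\rho>0$.

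\begin{defn}
The ideal $N$ is \emph{$(\cT,\rho)$-removable} if there are $O\in\cT$ and a nonempty set $\Phi\subset\Hom_R(O,A)$ such that the image $F$ of each member of $\Phi$ satisfies
\[
0<\ell(F)\le n^{3/4},\qquad \hom(N,F)\le\log_q|\Phi|+\rho\,\ell(F).
\]
\end{defn}

\begin{prp}\label{prp:removable}
The number of $(\cT,\rho)$-removable ideals of colength $n$ is at most
\[
|\cT|\sum_{1\le\lambda\le n^{3/4}}a_{n-\lambda}\,q^{(\rho+2\nu)\lambda}.
\]
\end{prp}

\begin{pf}
Write $\m O=yO$ with $y\in\m$. Every $R$-submodule $W\subset O$ of finite colength satisfies $\mu(W)\le\ell(W/yW)=\ell(O/yO)\le\nu$. So there are at most $q^{\nu\lambda}$ submodules $W$ of colength $\lambda$, and for each of them $\hom(O/W,O/W)\le\nu\lambda$.

For each removable $N$ choose $O$ and $\Phi$, and give each pair $(N,\varphi)$ with $\varphi\in\Phi$ the weight $1/|\Phi|$. We have to bound the total weight. Let $W=\ker\varphi$ have colength $\lambda$, let $F=O/W$, and let $N^+/N$ be the image of $\varphi$. The pair $(N,\varphi)$ is determined by $O$, $W$, $N^+$ and a surjection $N^+\to F$.

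Since $\hom(N^+,F)\le\hom(N,F)+\nu\lambda$, its weight is at most $q^{(\rho+\nu)\lambda-\hom(N^+,F)}$. So the pairs with given $O$, $W$ and $N^+$ have total weight at most $q^{(\rho+\nu)\lambda}$.
\end{pf}

\subsection{Colon ideals}

\begin{lmm}\label{lem:colon}
Let $f$ be an element of a commutative ring $B$. The number of ideals $N$ with given $I=N+fB$ and $N^\flat=N:f$ is at most $|\Hom(I/fB,B/N^\flat)|$.
\end{lmm}

\begin{pf}
The ideal $N$ is the kernel of the map $I\to B/N^\flat$ that sends $x+fb$ to $b$ for $x\in N$ and $b\in B$. Any two such maps agree on $fB$.
\end{pf}

For example, let $B$ be regular local of dimension two with a residue field of size $q'$, and let $f$ be a regular parameter. For $N$ of finite colength, $I$ is determined by its colength $c_0$, and the bound in the lemma is at most $q'^{\,c_0}$. By induction, $B$ has at most $(2q')^c$ ideals of colength $c$.

\section{General plane sections}\label{sec:plane}

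In this section we count the ideals that are neither special nor removable. Fix $0<\varepsilon<1$ and an integer $T$ with $\ln(\varepsilon T)>1/\varepsilon$. We assume that $n$ is large. The meaning of ``large'' and all implied constants depend only on $\varepsilon$.

Choose a prime $\delta$ between $3\log_2n$ and $7\log_2n$, and put
\[
\Delta=\delta\cdot T!=O(\log n),\qquad\beta=(3n/4)^{1/3}.
\]
Let $R\subset R'\subset R_1$ be the unramified extensions of $R$ of degrees $\delta$ and $\Delta$. We write $N',A'$ and $N_1,A_1$ for the base changes of $N$ and $A$.

\subsection{The choice of a plane}

Fix regular parameters $x_1,x_2,x_3$ of $R$. A \emph{linear form} is a nonzero combination $z\in R'$ of the $x_i$ with Teichm\"uller coefficients. Let $z=z_1,\dots,z_\delta$ be its Galois conjugates, and put $f=z_1\cdots z_\delta\in R$. Let $k=\ord N$ be the largest integer with $N\subset\m^k$.

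\begin{lmm}\label{lem:plane}
For every $N$ of colength $n$ there is a linear form $z$ such that $h=\ell(A'/zA')$ satisfies $\sqrt{h/2}\le\beta$, and $\ell(A'/(z_i,z_j)A')\le k$ for all $i\ne j$.
\end{lmm}

\begin{pf}
Let $B$ be the associated graded ring of $A$, with scalars extended to $\overline{\F}_q$. Let $\bar z\in B_1$ be general, and put $h_j=\dim(B/\bar zB)_j$. For $j\ge1$ let $\dim B_j=\sum_{i=1}^j\binom{k_i}{i}$ be the Macaulay expansion. Green's theorem \cite{Gr}, \cite[Theorem 4.2.12]{BH} states that $h_j\le\sum\binom{k_i-1}{i}$.

We claim that $\dim B_j\ge(j+2)h_j/2$. This is clear if $\dim B_j=\binom{j+2}2$. Otherwise $k_i=i+1$ for the $s\le j$ largest indices and $k_i\le i$ for the others. Then $h_j\le s$ and $\dim B_j\ge s(2j+3-s)/2$, which proves the claim.

Order a homogeneous basis of $B/\bar zB$ by degree, and let $\bar h$ be its size. The $i$-th element has a degree $j$ with $i\le\binom{j+2}2$, so $j+2\ge\sqrt{2i}$. Hence
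\[
n\ge\frac12\sum_{i=1}^{\bar h}\sqrt{2i}\ge\frac{(2\bar h)^{3/2}}6,
\]
that is, $\sqrt{\bar h/2}\le\beta$. We have $h\le\bar h$ whenever the initial form of $z$ acts on $B$ with maximal rank. This holds outside the zero locus of a nonzero minor of degree at most $n$.

Now view $z$ as a line in $\mathbf P^2(\F_{q^\delta})$. The minor excludes at most $n(q^\delta+1)$ lines. We also exclude the lines through an $\F_q$-point, of which there are at most $(q^2+q+1)(q^\delta+1)$.

Let $g\in N$ have order $k$, and let $C_g\subset\mathbf P^2$ be the curve defined by its initial form. If the point $z_i\cap z_j$ is not on $C_g$, then $g$ has valuation $k$ in $R'/(z_i,z_j)$, as required. By Galois symmetry it is enough to consider the points $x=z\cap\Fr^jz$ with $0<j<\delta$. The line $z$ contains $x$ and $\Fr^{-j}x$. These points are distinct, since $x$ is not rational and $\delta$ is prime. So $z$ is determined by $(x,j)$, and the condition $x\notin C_g$ excludes at most $\delta k(q^\delta+1)$ further lines.

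There are more than $q^{2\delta}$ lines in all, so some line remains.
\end{pf}

We fix such a $z$ for every $N$. Since $N\subset\m^k$, we have
\begin{equation}\label{eq:k}
k(k+1)\le2h,\qquad\text{and also}\qquad h\le\ell(A/fA)\le\delta h\le n^{3/4}.
\end{equation}
Put $S=R_1/zR_1$, $J=NS$ and $Q=A_1[z]$. Then $\ell(Q)=\ell(S/J)=h$. Multiplication by $z$ gives an exact sequence of $S$-modules
\begin{equation}\label{eq:QNJ}
0\to Q\to N_1/zN_1\to J\to0.
\end{equation}

\subsection{The defects of an ordinary ideal}

Consider all linear forms $z$, all rational points $P$ of level less than $T$ over $R_1/zR_1$, and all rational tangent directions at $P$ that are not tangent to an exceptional curve. For each such triple choose one $u\in S_P$ with this direction. Let $\cT$ be the resulting family of test curves $S_P/uS_P$. It does not depend on $N$. We have $\log_q|\cT|=O(\Delta)$, and we may take $\nu=2^T\Delta$.

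We call $N$ \emph{ordinary} if it is neither special nor $(\cT,\beta+2)$-removable.

\begin{prp}\label{prp:defect}
Let $N$ be ordinary, and let $P$ be a rational point of level less than $T$ over $S$. Then, for a suitable choice of $u$ and $w$,
\[
\tau_P(Q^\vee)=O(\sqrt h+n^{1/8}).
\]
\end{prp}

\begin{pf}
Choose $u,w$ with different directions among the elements defining $\cT$, both general for $Q^\vee$ and for $S/J$. This is possible because at most $2h+2$ directions are excluded. We use the notation of \S\ref{sec:curves}, and put $H=\Hom_S(O,Q)$ and $\kappa=\ell(H)=\ell(C)$. Lengths are taken over $R_1$ unless $R$ is indicated.

By Lemma \ref{lem:v} we have $v\le(d+1)\beta$ and $v=O(\sqrt h)$. By the same lemma and \eqref{eq:QNJ}, every quotient $F$ of $O$ of finite length satisfies
\begin{equation}\label{eq:NF}
\hom(N_1,F)\le\hom(Q,F)+v+\ell(F)\le\kappa+v+\ell(F).
\end{equation}

\smallskip
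{\it Step 1: $\ell(t^dH)=O(\Delta^2)$, and likewise $\ell(t'^dH')=O(\Delta^2)$.}

By Lemma \ref{lem:descent}(1), the trace identifies $H$ with $\Hom_R(O,A)$. This set has $q^{\Delta\kappa}$ elements. Let $F_\varphi\subset A$ be the image of $\Tr\varphi$. It is killed by $f$, so $\ell_R(F_\varphi)\le n^{3/4}$.

The module $O\otimes_RR_1$ is the sum of the $\Delta$ Galois conjugates of $O$. So $F_\varphi\otimes_RR_1$ is filtered by quotients of these conjugates. Since $N_1$ is Galois stable, \eqref{eq:NF} gives
\[
\hom_R(N,F_\varphi)\le\Delta\kappa+\Delta(d+1)\beta+\ell_R(F_\varphi).
\]
Let $\Phi$ be the set of $\varphi$ with $\ell_R(F_\varphi)\ge\Delta(d+1)$. If $|\Phi|\ge|H|/2$, then $\log_q|\Phi|\ge\Delta\kappa-1$, and $N$ is removable. Therefore $|\Phi|<|H|/2$.

Let $b_0$ be minimal with $t^{b_0}H=0$. We may assume $b_0>d$. At least half of the $\varphi$ satisfy $t^{b_0-1}\varphi\ne0$. For these $m_0\ell_R(F_\varphi)\ge b_0$, because $\m^{\ell_R(F_\varphi)}$ kills $\varphi$ and $\m O=t^{m_0}O$. Hence $b_0<m_0\Delta(d+1)$.

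For $e\in O$ write $H(e)=\{\varphi(e):\varphi\in H\}$. If $e\notin t^{d+1}O$, then $H(e)\supset H(t^{d+i})$ for all $i\ge0$. The elements $t^i$ with $i<m_0$ generate $O$ over $S$. It follows that $\ell(H(e))\ge\ell(t^dH)/m_0$.

If $\varphi\notin\Phi$, then $\Tr\varphi$ kills some $e\notin t^{d+1}O$, and $e$ matters only modulo $t^{b_0}$. By Lemma \ref{lem:descent}(1), the proportion of such $\varphi$ is at most $q^{\Delta b_0-\ell(t^dH)/m_0}$. This proportion exceeds $1/2$, so $\ell(t^dH)\le m_0(\Delta b_0+1)=O(\Delta^2)$. The same argument applies to $O'$.

\smallskip
{\it Step 2: $\ell(t^dC)\le v+O(\Delta^2)$.}

Decompose $H$ into cyclic $O$-modules. Let $b$ be the largest integer in $[1,d]$ such that more than $\Delta d$ summands have length at least $b$. If there is none, put $b=0$. Then
\[
\ell(t^bH)\le\ell(t^dH)+\Delta d^2=O(\Delta^2).
\]
If $b=0$ we are done, since $\ell(C)=\ell(H)$.

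Otherwise let $F=O/t^bO$. The module $\Hom(F,A_1)=H[t^b]$ has length $\kappa-\ell(t^bH)$. For $0\ne e\in F$, the values $\varphi(e)$ include all the values $\varphi(t^{b-1})$, so they form a module of length more than $\Delta d$. As $|F|\le q^{\Delta d}$, Lemma \ref{lem:descent}(1) shows that at least half of the $R$-linear maps $F\to A$ are injective. Since $N$ is not removable,
\[
\Delta\hom(N_1,F)=\hom_R(N,F)>\Delta\big(\kappa-\ell(t^bH)\big)-1.
\]
On the other hand $\hom(Q,F)=\ell(C/t^bC)\le\kappa-\ell(t^dC)$. The first inequality in \eqref{eq:NF} now gives $\ell(t^dC)\le v+b+\ell(t^bH)+1$.

\smallskip
{\it Step 3: the pairing has small rank.}

Restrict the pairing of Proposition \ref{prp:pairing} to those $\alpha:Q\to E$ that extend to $N_1/zN_1$. They form a submodule of colength at most $\ext^1_S(J,E)\le v$. By Steps 1 and 2, the restricted pairing has rank
\[
\varrho\ge\tau_P(Q^\vee)-O(\sqrt h+\Delta^2).
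\]
It suffices to prove $\varrho<2n^{1/8}$. Suppose the contrary.

Let $V$ be the quotient of $\Hom(E',Q)=\Hom(E',A_1)$ by the left kernel, so that $\dim V=\varrho$. Let $V^i$ be the image of $\Hom(E',\m^iA_1)$ in $V$. Take the least $j$ with $\dim V^j<\varrho/2$. Then $j\ge1$, and
\begin{equation}\label{eq:ii}
\hom(E',A_1)-\hom(E',\m^jA_1)\ge n^{1/8}.
\end{equation}

Put $s=\dim V^{j-1}\ge n^{1/8}$. Choose $\varphi_1,\dots,\varphi_s:E'\to\m^{j-1}A_1$ and $\alpha_1,\dots,\alpha_s:N_1\to E$ that are dual under the pairing. By Lemma \ref{lem:E}(1), the composite
\[
E'^{\,s}\to Q\to N_1/zN_1\to E^s
\]
is surjective. For the same reason $\alpha_1\varphi_1$ is surjective, so $E'\cong E$.

The middle map is multiplication by $z$. Hence $(\alpha_1,\dots,\alpha_s)$ maps $(N\cap\m^j)\otimes_RR_1$ onto $E^s$. Since $s>\Delta d$, Lemma \ref{lem:descent}(2) provides a combination of the $\alpha_i$ that maps $N\cap\m^j$ onto $E$.

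Now regard $E$ as an $R$-module. Its length is $\Delta d\le n^{1/20}$. We have just verified condition (i) of Definition \ref{def:special}, and \eqref{eq:ii} gives condition (ii). So $N$ is special, a contradiction.
\end{pf}

\begin{cor}\label{cor:hom}
Let $N$ be ordinary, and let $J'\subset S$ be any ideal of colength at most $h$. Then
\[
\hom(J',Q)\le
\begin{cases}
\big(1+(1+5\varepsilon)\beta\big)h&\text{if }h\ge n^{1/2},\\
3n^{1/4}h&\text{if }h<n^{1/2}.
\end{cases}
\]
\end{cor}

\begin{pf}
The second case follows from Proposition \ref{prp:hom} and \eqref{eq:sum}. Assume $h\ge n^{1/2}$, and write $\sigma_P=\sigma_P(Q^\vee)$.

Let $\cK_\eta=\{P:\sigma_P>\eta\}$. By \eqref{eq:sum} we have $\int_0^\infty|\cK_\eta|\,d\eta\le h$. By the choice of $T$, there is therefore $\eta\in[h/T,\varepsilon h]$ with $\eta|\cK_\eta|\le\varepsilon h$.

The set $\cK_\eta$ is a cluster with fewer than $T$ points. Since $Q$ is defined over $R'$, the absolute Galois group of $\F_{q^\delta}$ permutes these points. So they are rational over $\F_{q^\Delta}$. By Proposition \ref{prp:defect}, their defects sum to $o(h)$. Lemma \ref{lem:num} and \eqref{eq:sum} give
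\[
\sum_P\sigma_P^2\le\tfrac14(1+3\varepsilon)^2h^2+\eta h\le\tfrac14(1+5\varepsilon)^2h^2.
\]
Now apply Proposition \ref{prp:hom} and the bound $\sqrt{h/2}\le\beta$.
\end{pf}

\subsection{Counting ordinary ideals}

\begin{prp}\label{prp:ordinary}
The number of ordinary ideals of colength $n$ is at most
\[
\sum_{1\le\lambda\le n^{3/4}}a_{n-\lambda}\,q^{(1+7\varepsilon)\beta\lambda}.
\]
\end{prp}

\begin{pf}
Put $I=N+fR$ and $\lambda=\ell(R/I)$. Then $N^\flat=N:f$ has colength $n-\lambda$, and $R/N^\flat\cong fA\subset A$. By Lemma \ref{lem:colon}, it is enough to prove two statements:
\begin{enumerate}
\item[(a)] $\hom(I/fR,A)\le(1+6\varepsilon)\beta\lambda$;
\item[(b)] for given $\lambda$, at most $q^{\varepsilon\beta\lambda}$ pairs $(z,I)$ occur.
\end{enumerate}

We work over $R'$. Let $I_i=IR':z_1\cdots z_{i-1}$, and let $J_i$ be the image of $I_i$ in $S_i=R'/z_iR'$. Then $J_i\supset NS_i$, and $IR'/fR'$ is filtered by the $J_i$. With $B_i=z_1\cdots z_{i-1}A'$ we have $S_i/J_i\cong B_i/z_iB_i$. So the colengths $h_i$ of the $J_i$ satisfy $h_i\le h$ and $\sum h_i=\lambda$.

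(a) We have $\hom(I/fR,A)\le\sum_i\hom(J_i,A'[z_i])$. After Galois conjugation and base change, Corollary \ref{cor:hom} applies to each term. If $h<n^{1/2}$, the sum is at most $3\delta n^{1/4}h\le\beta\lambda$.

If $h\ge n^{1/2}$, we use Lemma \ref{lem:plane} and \eqref{eq:k} to get
\[
h_i=\ell(B_i[z_i])\ge h-\ell\big(A'/(B_i+z_iA')\big)\ge h-\delta k\ge h-\delta\sqrt{2h}.
\]
Thus $\lambda=(1-o(1))\delta h$, and (a) follows.

(b) There are at most $q^{3\delta}$ choices of $z$. By the remark after Lemma \ref{lem:colon}, there are $q^{O(\delta\lambda)}$ choices of $(J_1,\dots,J_\delta)$.

Given these, we recover $IR'=I_1$ from $I_{\delta+1}=R'$ by $\delta$ applications of Lemma \ref{lem:colon}. The module $R'/I_{i+1}$ is filtered by the $S_j/J_j$ with $j>i$. So there are at most $\prod_{i<j}|\Hom(J_i,S_j/J_j)|$ choices of $I$.

By Lemma \ref{lem:plane} we have $\ell((S_j/J_j)[z_i])\le k$ for $i\neq j$. In particular $\ord J_j\le k$ for all $j$, and so $\mu(J_j)\le k+1$. Hence
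\[
\hom(J_i,S_j/J_j)\le k(k+1)\le2\lambda.
\]
The total number of pairs $(z,I)$ is $q^{O(\delta^3\lambda)}$, which proves (b).
\end{pf}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Local rings}\label{sec:local}

In this subsection we prove Theorem \ref{thm:main}.

We begin with the upper bound. By Propositions \ref{prp:special}, \ref{prp:removable} and \ref{prp:ordinary}, for $n\ge n_0(\varepsilon)$ we have
\[
a_n\le4\sum_{1\le\lambda\le n^{3/4}}a_{n-\lambda}\,q^{(1+7\varepsilon)\beta\lambda}.
\]
Put $\psi(x)=(1+9\varepsilon)(3x/4)^{4/3}$. After enlarging $n_0$, we have $\psi(n)-\psi(n-\lambda)\ge(1+8\varepsilon)\beta\lambda$ for $\lambda\le n^{3/4}$, and $4\sum_{\lambda\ge1}2^{-\varepsilon\beta\lambda}\le1$. Induction on $n$ gives
\begin{equation}\label{eq:upper}
\log_qa_n\le3n_0^2+(1+9\varepsilon)(3n/4)^{4/3}\qquad\text{for all }n,
\end{equation}
where $n_0$ depends only on $\varepsilon$.

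For the lower bound, let $k$ be maximal with $\binom{k+3}3\le n$, and put $\mathfrak p=(x_1,x_2)$. The vector space $\m^{k-1}\mathfrak p/\m^k\mathfrak p$ has dimension $e=\binom{k+2}2-1$. So there are at least $q^{\lfloor e^2/4\rfloor}$ ideals $V$ with $\m^k\mathfrak p\subset V\subset\m^{k-1}\mathfrak p$.

For each of them, $s=n-\ell(\mathfrak p/V)$ is at least $k+1$. The ideal $N=V+x_3^sR$ then satisfies $N\cap\mathfrak p=V$ and has colength $n$. Finally, $e^2/4\sim(6n)^{4/3}/16=(3n/4)^{4/3}$.
\hfill$\blacksquare$

\subsection{Finitely generated rings}

We prove Corollary \ref{cor:rings}. The lower bound follows from Theorem \ref{thm:main} at a maximal ideal with residue field $\F_{q_0}$.

An ideal of finite index is determined by its localizations. Their colengths $n_\m$ satisfy $\prod q_\m^{n_\m}\le X$, where $q_\m=|\Lambda/\m|$. The zeta function of $\Spec\Lambda$ converges for $\operatorname{Re}s>3$ \cite{Ser}, so there are $O(X^4)$ such families $(n_\m)$.

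Put $y_\m=n_\m\log_{q_0}q_\m$. Then $\sum y_\m\le\log_{q_0}X$ and $n_\m^{4/3}\log_{q_0}q_\m\le y_\m^{4/3}$. By \eqref{eq:upper}, the number of ideals with given $(n_\m)$ has logarithm to the base $q_0$ at most
\[
3n_0^2\log_{q_0}X+(1+9\varepsilon)\sum_\m\big(\tfrac34y_\m\big)^{4/3}\le3n_0^2\log_{q_0}X+(1+9\varepsilon)\big(\tfrac34\log_{q_0}X\big)^{4/3}.
\]
This gives the upper bound.
\hfill$\blacksquare$

\subsection{Metabelian groups}

We prove Corollary \ref{cor:groups}. Let $M$ be the free metabelian group on generators $g_1,g_2$. A group of order at most $X$ has at most $X^2$ generating pairs. So it is enough to count the normal subgroups $K$ of $M$.

The derived subgroup $M'$ is the free module over $\Lambda=\Z[x^{\pm1},y^{\pm1}]$ generated by $[g_1,g_2]$. A normal subgroup $K$ of index at most $X$ is determined by three data:
\begin{enumerate}
\item the ideal $K\cap M'$ of $\Lambda$, which has index at most $X$;
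\item the subgroup $KM'/M'$ of $\Z^2$, for which there are at most $X^2$ choices;
\item lifts modulo $K\cap M'$ of a basis of that subgroup, for which there are at most $X^2$ choices.
\end{enumerate}
Corollary \ref{cor:rings} gives the upper bound for order at most $X$. If $M/K$ has order $p^n$, then $K\cap M'$ contains a power of $\m=(p,x-1,y-1)$. So Theorem \ref{thm:main} gives the upper bound for order $p^n$.

For the lower bound, let $k$ be maximal with $\binom{k+3}3+2(k+1)\le n$. Let $N$ be any ideal with $\m^{k+1}\subset N\subset\m^k$, viewed as a normal subgroup of $M$. We have $(x^{p^j}-1)/(x-1)\in\m^j$, and similarly for $y$. So $g_1^{p^j}$ and $g_2^{p^{j'}}$ are central modulo $N$ whenever $j,j'\ge k+1$.

Together with $N$ these two elements generate a normal subgroup $K$ with $K\cap M'=N$ and index $p^{j+j'}|\Lambda/N|$. We can choose $j$ and $j'$ so that this index is $p^n$. There are $p^{(1+o(1))(3n/4)^{4/3}}$ choices of $N$. This proves the lower bound for order $p^n$, and the case $p=2$ gives the lower bound for order at most $X$.
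\hfill$\blacksquare$

\section{Expectations in higher dimension}\label{sec:higher}

For a regular local ring of dimension $D\ge4$, the ideals between two consecutive powers of $\m$ suggest that
\[
\log_qa_n\sim\frac{D^2}{4\,(D!)^{2/D}}\,n^{2-2/D}.
\]
We expect this to hold for every fixed $q$, but we do not prove it. The counting arguments of \S\ref{sec:corr} work in any dimension, up to constants. Dimension three enters through the plane section: the duality (F3) and the point bases of \S\ref{sec:surface} are specific to surfaces.

\appendix
\section{Descent along unramified extensions}\label{app}

\subsection{Traces of homomorphisms}

Let $R_1$ be the unramified extension of $R$ of degree $\Delta$. For an $R$-module $M$ put $M_1=M\otimes_RR_1$, and let $\Tr:M_1\to M$ be induced by the trace.

\begin{lmm}\label{lem:descent}
Let $F$ be a finitely generated $R_1$-module.
\begin{enumerate}
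\item Let $A$ be an $R$-module of finite length. Then $\varphi\mapsto\Tr\varphi$ is a bijection $\Hom_{R_1}(F,A_1)\to\Hom_R(F,A)$. Let $e\in F$, and suppose that the values $\varphi(e)$ form an $R_1$-module of length $s$. Then the proportion of $\varphi$ with $\Tr\varphi(e)=0$ is at most $q^{-s}$.
\item Suppose that $F$ has length $d$ and that $(\alpha_1,\dots,\alpha_s):M_1\to F^s$ is surjective, with $s>\Delta d$. Then some $R_1$-linear combination of the $\alpha_i$ maps $M$ onto $F$.
\end{enumerate}
\end{lmm}

\begin{pf}
(1) The trace form is perfect, so $A_1\cong\Hom_R(R_1,A)$, and the first assertion is adjunction. Let $W\subset A_1$ be the module of values. For dual bases $b_i,b_i^*$ of $R_1$ and $x\in W$ we have $x=\sum b_i^*\Tr(b_ix)$. So $W\subset(\Tr W)_1$, and $\Tr W$ has at least $q^s$ elements. The additive map $\varphi\mapsto\Tr\varphi(e)$ has image $\Tr W$, which proves the second assertion.

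(2) Suppose that $\sum c_i\alpha_i$ is not surjective on $M$. By Nakayama's lemma there is a nonzero $\F_{q^\Delta}$-linear form $\xi$ on $F/\m F$ such that
\[
\Tr\Big(\sum_i\bar c_i\,\xi\alpha_i(x)\Big)=0\qquad\text{for all }x\in M,
\]
where $\bar c_i$ is the residue of $c_i$. For a given $\xi$, the vectors $(\xi\alpha_i(x))_i$ span $\F_{q^\Delta}^{\,s}$ over $\F_{q^\Delta}$. So they form an $\F_q$-space of dimension at least $s$, and the condition holds for a proportion at most $q^{-s}$ of the vectors $\bar c$. There are fewer than $q^{\Delta d}$ nonzero forms $\xi$. Hence some $\bar c$ satisfies none of these conditions.
\end{pf}

\end{document}
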